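# Local and global Lyapunov exponents for affine plane polynomial automorphisms

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f$ be a polynomial automorphism of the affine plane of dynamical degree $d\ge2$. Over a non-archimedean field, we compare the Lyapunov exponent of $f$ with the size of the coefficients of its normal form. The error term vanishes when the residue characteristic is $0$ or larger than $d$. We deduce that, over a number field, the sum of the Lyapunov exponents over all places is comparable to the moduli height of $f$. This is the counterpart for automorphisms of Silverman's conjecture on the critical height. We also show that, in residue characteristic $0$, the topological entropy of $f$ is either $0$ or $\log d$.

## Introduction

The critical height of a rational function over $\overline{\mathbb Q}$ is the sum of the canonical heights of its critical points. Silverman [Si] conjectured that it is comparable to an ample height on the moduli space, away from the flexible Lattès maps. Ingram proved this first for polynomials [I1] and then for all rational functions [I2]. For a polynomial of degree $d$, the Lyapunov exponent at a place $v$ is $\log|d|_v$ plus the sum of the $v$-adic Green function over the critical points. By the product formula, the critical height is therefore the sum of the local Lyapunov exponents.

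A polynomial automorphism has no critical points, but this sum still makes sense. Over $\mathbb C$, its exponent is again an escape rate, namely that of the unstable critical points of Bedford and Smillie [BS2]. Cantat and Dujardin [CD] recently estimated the complex exponent, and they point out that non-archimedean techniques for this question are missing. Irokawa [Ir] showed that a non-archimedean exponent governs degenerations of complex Hénon maps. In this paper we estimate the exponent at every place, uniformly enough to sum the estimates.

We first fix the normal form. Put
$$f=f_{m-1}\circ\cdots\circ f_0,\qquad f_n(x,y)=(P_n(x)-a_ny,\;x),\qquad P_n(x)=x^{d_n}+\sum_{l=2}^{d_n}c_{n,l}x^{d_n-l},$$
where $a_n\ne0$ and $d_n\ge2$. Such an $f$ is said to be in *normal form*. It has degree $d=\prod d_n$ and Jacobian $\operatorname{Jac}f=\prod a_n$.

Over an algebraically closed field of characteristic $0$, every automorphism of $\mathbb A^2$ of dynamical degree at least $2$ is conjugate to a normal form. The normal form is unique up to cyclic permutation of the factors and diagonal conjugation by roots of unity (Friedland–Milnor [FM]).

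Over a valued field, we set
$$\|f\|=\max\{1,|a_n|,|c_{n,l}|\},\qquad \chi(f)=\lim_{n\to\infty}\frac1n\int\log\|Df^n\|\,d\mu_f ,$$
where $\mu_f$ is the equilibrium measure (see §1). Throughout, $c$ and $C$ denote positive constants that depend only on $d$ and may change from line to line.

In §§1–3 we prove the following local estimate.

**Theorem A** (cf. Lemma 2.2, Theorem 3.1). *Let $\Omega$ be an algebraically closed field, complete for a non-trivial non-archimedean absolute value, in which $d!\neq0$. Every normal form $f$ of degree $d$ over $\Omega$ satisfies*
$$c\log\|f\|+C\log|d!|\;\le\;\chi(f)\;\le\;(d-1)\log\|f\|.$$

The proof counts escaping critical points of the first coordinate of $f^n$ along a horizontal line. This polynomial is not a composition of polynomials of small degree. It can therefore be wildly ramified in every positive residue characteristic, and the Riemann–Hurwitz count is not available. Instead, we show that a definite proportion of the image of the line is not too steep, since otherwise its tangent vectors would decay too fast. On that part, Rouché's theorem produces the critical points.

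In §4 we study entropy. On the Berkovich projective line, Favre and Rivera-Letelier proved that zero entropy characterizes potential good reduction [FR1], and that the entropy of a tame map is the logarithm of an integer [FR2]. Favre, Truong and Xie [FTX] conjectured the first statement for polarized endomorphisms in any dimension. For plane automorphisms we obtain a complete answer in residue characteristic $0$.

Let $K_f$ be the compact set of points of the Berkovich plane with bounded two-sided orbit. After replacing $f$ by a normal form of $f^{-1}$ if necessary, we may assume $|\operatorname{Jac}f|\le1$.

**Theorem B** (cf. Theorem 4.2). *Suppose that $\Omega$ has residue characteristic $0$ and that $|\operatorname{Jac}f|\le1$.*

1. *If $\|f\|=1$, then $h_{\rm top}(f|_{K_f})=0$.*
2. *If $\|f\|>1$, then $\mu_f$ is carried by the classical points, and $h_{\mu_f}(f)=h_{\rm top}(f|_{K_f})=\log d$.*

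Next let $f$ be a normal form over a number field $K$. With $n_v=[K_v:\mathbb Q_v]/[K:\mathbb Q]$, we put
$$h(f)=\sum_v n_v\log\|f\|_v,\qquad h_{\rm Lyap}(f)=\sum_v n_v\,\chi_v(f).$$
Both depend only on the conjugacy class of $f$ over $\overline{\mathbb Q}$. We call them the *moduli height* and the *Lyapunov height*. Our main result compares them.

**Theorem C** (cf. Theorem 6.1). *Every polynomial automorphism $f$ of $\mathbb A^2$ over $\overline{\mathbb Q}$ of dynamical degree $d\ge2$ satisfies*
$$c\,h(f)-C\;\le\;h_{\rm Lyap}(f)\;\le\;(d-1)\,h(f)+C .$$

There is no exceptional locus and no condition on the Jacobian. Over function fields the same inequalities hold with $C=0$.

We always have $\chi_v(f)\ge\log|d|_v$. For a polynomial in one variable, equality at every place means that it is post-critically finite. Thus the second part of the next statement corresponds to the bounded height theorem of [I1].

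**Corollary D** (cf. Corollary 6.2). *Fix $d\ge2$.*

1. *For all $B$ and $D$, only finitely many normal forms of degree $d$ over number fields of degree at most $D$ satisfy $h_{\rm Lyap}(f)\le B$.*
2. *The normal forms of degree $d$ with $\chi_v(f)=\log|d|_v$ for all $v$ form a set of bounded height.*

## 1. Green functions and Lyapunov exponents

In §§1–2, $\Omega$ is either $\mathbb C$ or a field as in Theorem A. We work on $\mathbb C^2$ or on the Berkovich plane, respectively. We set
$$\kappa=1\ \ \text{if }\Omega=\mathbb C,\qquad \kappa=-\log|d!|\ \ \text{otherwise}.$$
Vectors carry the maximum norm and matrices the operator norm.

Extend $P_n,a_n,d_n$ to $n\in\mathbb Z$ with period $m$. Define $x_n\in\Omega[x,y]$ by
$$x_0=x,\qquad x_{-1}=y,\qquad x_{n+1}+a_nx_{n-1}=P_n(x_n).\tag{1.1}$$
Then $f^n=(x_{nm},x_{nm-1})$. The degrees $e_n=\deg x_n$ satisfy $e_{-1}=e_0=1$, $e_{n+1}=d_ne_n$ for $n\ge0$, and $e_{n-1}=d_ne_n$ for $n<0$. The leading form of $x_n$ is $x^{e_n}$ for $n\ge0$, and a multiple of $y^{e_n}$ for $n<0$.

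The Green functions $G^\pm=\lim d^{-n}\log^+\|f^{\pm n}\|$ exist; in the non-archimedean case this is due to Kawaguchi [Ka]. The *equilibrium measure* $\mu_f$ is the Monge–Ampère measure of the metric on $\mathcal O_{\mathbb P^2}(1)$ defined by $G=\max\{G^+,G^-\}$ (see [BS1, DF, Ir]). We use the standard fact that uniform convergence of continuous semipositive metrics implies weak convergence of their Monge–Ampère measures (see [CL, Gu] for the non-archimedean case).

Let $\omega$ be the Haar measure of the unit torus in $\mathbb C^2$, or the Dirac mass at the Gauss point. For $j<0\le k$, the map $(x_j,x_k):\mathbb A^2\to\mathbb A^2$ is finite of degree $e_je_k$. We put
$$\mu_{j,k}=\frac1{e_je_k}(x_j,x_k)^*\omega .$$
Note that $f_*\mu_{j,k}=\mu_{j-m,k-m}$ for $k\ge m$.

**Lemma 1.1.** *The measures $\mu_{j,k}$ are supported in a fixed bidisc, and they converge to $\mu_f$ as $j\to-\infty$ and $k\to+\infty$.*

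*Proof.* Put $u_n=\log^+(|x_n|/B)$. If $B\geq 1$ is large, (1.1) gives
$$d_nu_n\le\max\{u_{n-1},u_{n+1}\},\qquad u_{n\pm1}\le\max\{d_nu_n,u_{n\mp1}\}+O(1).$$
If $j<n<k$ and $u_n>0$, the first inequality propagates in one of the two directions. Thus $u_k\ge d_n\cdots d_{k-1}u_n$ or $u_j\ge d_{j+1}\cdots d_nu_n$. It follows that
$$G_{j,k}:=\max\{u_j/e_j,\,u_k/e_k\}=\max_{j\le n\le k}u_n/e_n .$$
This proves the assertion on supports.

It also shows that $0\le G_{j,k+1}-G_{j,k}\le O(1/e_{k+1})$, and similarly in $j$. So $G_{j,k}$ converges uniformly, and the limit is $G$. Replacing $B$ by $1$ changes $G_{j,k}$ by $o(1)$. The new function defines the normalized pull-back of the standard metric by the endomorphism $(x_j^{e_k}:x_k^{e_j}:1)$ of $\mathbb P^2$. Its Monge–Ampère measure is $\mu_{j,k}$. ∎

In particular $\mu_f$ is invariant, and $\chi(f)$ exists by subadditivity. The lemma also shows that a cyclic permutation of the factors transports $\mu_f$, so it does not change $\chi(f)$. Since $\|M\|^2\ge|\det M|$, we have
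$$\chi(f)\ge\tfrac12\log|\operatorname{Jac}f|.\tag{1.2}$$

We now restrict to a horizontal line. If $\Omega=\mathbb C$, let $y$ range over the unit circle. Otherwise, fix a complete algebraically closed extension $L$ of $\Omega$ with $|L^\times|=\mathbb R_{>0}$, containing a unit $y$ whose reduction is transcendental over the residue field of $\Omega$.

Put $q_n(t)=x_n(t,y)$, which is monic of degree $e_n$ for $n\ge0$, and set
$$\Gamma_N=\frac1{e_N}\sum_{q_N'(z)=0}\log^+|q_N(z)| .$$
Zeros are always counted with multiplicity. Over $\mathbb C$, we also average the right-hand side over $y$.

**Proposition 1.2.** *One has $\chi(f)\ge\log|d|+\limsup_{n\to\infty}\Gamma_{nm}/n$. In particular $\chi(f)\ge\log|d|$.*

*Proof.* Let $N=nm$. The product of $q_N'$ over the roots of $q_N-w$ is $\pm e_N^{e_N}\prod_z(q_N(z)-w)$, where $z$ runs over the zeros of $q_N'$. Integrating the logarithm of its absolute value against $\omega$ in $(y,w)$, we get
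$$\log|e_N|+\Gamma_N=\int\log\Big|\frac{\partial x_N}{\partial x}\Big|\,d\mu_{-1,N}\le\int\log\|Df^n\|\,d\mu_{-1,N}.$$
Cut $f^n$ into blocks of $k$ iterates. By Lemma 1.1, the right-hand side is at most $\frac nk\int\log\|Df^k\|\,d\mu_f+o(n)$. Now divide by $n$, let $n\to\infty$, and then let $k\to\infty$. ∎

## 2. Escape radii and critical values

In this section we attach to $f$ a polynomial in one variable with a large critical value.

Put $\rho_n=\max_l|c_{n,l}|^{1/l}$. There is a unique $m$-periodic sequence $R_n>0$ such that
$$R_n^{d_n}=\max\{\rho_n^{d_n},\;R_{n+1},\;|a_n|R_{n-1}\}.\tag{2.1}$$
Indeed, $(\log R_n)$ is the fixed point of a contraction of $\mathbb R^m$. We set
$$\ell=\log\max_nR_n,\qquad \alpha_n=\frac{R_{n+1}}{R_n^{d_n}},\qquad \beta_n=\frac{|a_n|R_{n-1}}{R_n^{d_n}} .$$
Thus $0<\alpha_n,\beta_n\le1$. Products without limits are taken over one period.

**Lemma 2.1.** *One has $0\le\ell/d\le\log R_n\le\ell$ and $\ell\le\log\|f\|\le d\ell$. Moreover,*
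$$e^{-(d-1)\ell}\le\prod\alpha_n\le e^{-\ell},\qquad \prod\beta_n=|\operatorname{Jac}f|\prod\alpha_n.\tag{2.2}$$

*Proof.* Iterating $R_{n+1}\le R_n^{d_n}$ gives the first assertion. By (2.1), the numbers $|a_n|$ and $|c_{n,l}|$ are at most $R_n^{d_n}$. At an index where $R_n$ is maximal, (2.1) gives $R_n\le\max\{\rho_n,1,|a_n|\}\le\|f\|$. Finally, $\prod\alpha_n=\prod R_n^{1-d_n}$ and $\sum(d_n-1)\le d-1$. ∎

**Lemma 2.2.** *A bounded two-sided orbit satisfies $|x_n|\le R_n$ for all $n$ if $\Omega$ is non-archimedean, and $|x_n|\le4R_n$ if $\Omega=\mathbb C$. One has $\chi(f)\le(d-1)\log\|f\|$ in the first case and $\chi(f)\le(d-1)\log\|f\|+C$ in the second.*

*Proof.* Let $z_n=|x_n|/R_n$ and $Z=\sup z_n$. In the non-archimedean case, $z_n>1$ implies $z_n^2\le Z$ by (1.1). Over $\mathbb C$, $z_n\ge4$ implies $\frac{11}{12}z_n^2\le2Z$. This gives the bounds on $Z$. On the support of $\mu_f$, the derivative of the $n$-th factor then has norm at most $\|f\|^{d_n-1}$, up to a factor $C$ in the complex case. ∎

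Fix $i\ge0$. We call the coefficients $c_{n,l}$ with $i\le n<i+m$ and $a_n$ with $i<n<i+m$ the *parameters at $i$*. Give $c_{n,l}$ the weight $le_n/e_i$ and $a_n$ the weight $(e_{n+1}-e_{n-1})/e_i$. Give variables $t$ and $s$ the weights $1$ and $d_i$.

For $0\le k\le m$, (1.1) gives
$$x_{i+k}=Q_{i,k}(x_i,\;a_ix_{i-1}),\tag{2.3}$$
where $Q_{i,k}(t,s)$ is a polynomial with integer coefficients in $t$, $s$ and the parameters. It is weighted homogeneous of weight $e_{i+k}/e_i$. We put $Q_i(t)=Q_{i,m}(t,0)$. This polynomial is monic of degree $d$, has no term in $t^{d-1}$, and depends only on $i$ modulo $m$.

**Proposition 2.3.** *Suppose that $\ell>0$ and $\beta_i<1$.*

1. *Each parameter at $i$ of weight $w$ has absolute value at most $R_i^w$, and equality holds for at least one of them.*
2. *$Q_i$ has a critical point $\gamma$ with $|Q_i(\gamma)|\ge e^{-C\kappa}R_i^d$.*

*Proof.* We may assume $i=0$.

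(1) We have $\rho_n\le R_n\le R_0^{e_n}$. For $n>0$ we also have
$$|a_n|\le R_n^{d_n}/R_{n-1}\le R_n^{d_n-1/d_{n-1}}\le R_0^{e_{n+1}-e_{n-1}}.$$
By (2.2), there is a first index $j\in[0,m)$ with $\alpha_j<1$. Then $R_n=R_0^{e_n}$ for $0\le n\le j$. By (2.1), either $\rho_j=R_j$ or $\beta_j=1$. In the first case some $c_{j,l}$ gives equality. In the second case $j>0$, and $a_j$ gives equality.

(2) We first claim that, over any field in which $d!\ne0$, the critical values of $Q_0$ can all vanish only if all the parameters vanish.

If they all vanish, then $Q_0$ has a single root, so $Q_0=t^d$. Write $b_n=Q_{0,n}(t,0)$, and suppose that $b_{n+1}=t^{e_{n+1}}$ for some $n\ge1$. By (1.1), $b_n^{d_n}-t^{e_nd_n}$ has degree less than $(d_n-1)e_n$. It is also the product of $b_n-t^{e_n}$ with a polynomial of degree exactly $(d_n-1)e_n$. Hence $b_n=t^{e_n}$, and
$$\sum_lc_{n,l}t^{(d_n-l)e_n}=a_nb_{n-1}.$$
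Since $0<\deg b_{n-1}<e_n$, both sides vanish. Descending induction ends with $P_0=b_1=t^{d_0}$, which proves the claim.

The elementary symmetric functions $\sigma_1,\dots,\sigma_{d-1}$ of the critical values are polynomials in the parameters over $\mathbb Z[1/d!]$, and $\sigma_k$ has weight $kd$. By the claim and the Nullstellensatz, each parameter $u$ satisfies an identity $u^M=\sum_k U_k\sigma_k$ with weighted homogeneous $U_k$ over $\mathbb Z[1/d!]$.

Take $u$ for which equality holds in (1), and let $V$ be the largest absolute value of a critical value. The identity gives $1\le e^{C\kappa}\max_k(V/R_0^d)^k$, as required. ∎

The Nullstellensatz identity makes the constant in (2) trivial at almost all places of a number field. This standard device is used for Green functions in [Ka].

## 3. Non-archimedean Lyapunov exponents

In this section $\Omega$ is non-archimedean. By Lemmas 2.1 and 2.2, Theorem A follows from the next statement.

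**Theorem 3.1.** *One has $\chi(f)\ge c\,\ell-C\kappa$.*

We need some notation and several lemmas. For a closed disc $\Delta\subset L$, let $\|\cdot\|_\Delta$ be the supremum norm on $L[t]$, which is multiplicative. The preimage of a closed disc under a non-constant polynomial is a finite disjoint union of closed discs, called its *components*. Each component $\Delta$ maps onto the given disc with some degree $\delta(\Delta)$.

**Lemma 3.2.** *Let $q$ be monic, and let $\Delta$ run over the components of $\{|q-w|\le r\}$. For a non-zero polynomial $g$ with leading coefficient $g_0$,*
$$\sum_\Delta\delta(\Delta)\log\|g\|_\Delta=\deg q\cdot\log|g_0|+\sum_{g(z)=0}\log\max\{|q(z)-w|,\,r\}.$$

*Proof.* It suffices to treat $g=t-z$. Factor $q-w$ into linear factors. If $z$ lies in no component, the left-hand side is $\log|q(z)-w|$. If $z$ lies in the component $\Delta_0$, it is $\log\|q-w\|_{\Delta_0}=\log r$. ∎

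Put $A=|d|^{-1}\le e^\kappa$ and
$$\mathcal D_n=\{t\in L:\ |q_n(t)|\le AR_n\}.$$

**Lemma 3.3.** *Let $0\le n\le N$. If $|q_n(t)|>R_n$, then $|q_N(t)|=|q_n(t)|^{e_N/e_n}$. One has $\mathcal D_{n+1}\subset\mathcal D_n$, and a component $\Delta$ of $\mathcal D_n$ contains exactly $\delta(\Delta)e_N/e_n$ zeros of $q_N$.*

*Proof.* Put $z_n=|q_n(t)|/R_n$, so that $z_{-1}\le1$. If $z_n>\max\{1,z_{n-1}\}$, then (1.1) gives $|q_{n+1}(t)|=|q_n(t)|^{d_n}$ and $z_{n+1}>z_n$. This applies from the first index with $z_n>1$ onwards, which proves the first two assertions. For the last, compare the growth of the norms of $q_n$ and $q_N$ on discs slightly larger than $\Delta$. ∎

Fix a large $N=nm$, and choose a zero of $q_N$ uniformly at random. For $0\le i\le N$, let $\Delta_i$ be the component of $\mathcal D_i$ that contains it. A given component $\Delta$ occurs with probability $\delta(\Delta)/e_i$. By Lemma 3.2,
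$$\mathbb E\log\|g\|_{\Delta_i}\ge\log|g_0|+\frac{\deg g}{e_i}\log R_i.\tag{3.1}$$

Next we separate scales. By Proposition 1.2 we may assume $\ell>0$. Put $\varepsilon=1/(2000m^2)$. By the pigeonhole principle, there is a number $T=\varepsilon^k\ell/(2m)$ with $0\le k\le2m$ such that none of the $2m$ numbers $-\log\alpha_i$, $-\log\beta_i$ lies in $(\varepsilon T,T)$. We set
$$\theta=\frac T{20m},\qquad\text{so that}\qquad m\varepsilon T=\frac\theta{100}\quad\text{and}\quad\theta\ge c\,\ell .$$

If $\log|\operatorname{Jac}f|>T/10$, Theorem 3.1 follows from (1.2). For any fixed $c_1>0$, it follows from $\chi(f)\ge-\kappa$ when $\kappa>c_1\ell$. So we assume from now on that
$$\log|\operatorname{Jac}f|\le T/10,\qquad \kappa\le c_1\ell.\tag{3.2}$$
We write $X\lesssim Y$ for $X\le e^{C\kappa}Y$. We take $c_1=c_1(d)$ so small that each of the finitely many terms $C\kappa$ below is at most $\theta/100$.

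Call an index $i$ *weak* if $\beta_i\le e^{-T}$. By (2.2) and (3.2), each period contains a weak index, and also an index $j$ with $\alpha_j\le e^{-T}$. For a weak $i$, we say that a component $\Delta$ of $\mathcal D_i$ is *flat* if
$$\frac{\|q_i'\|_\Delta}{R_i}\ \ge\ e^\theta\beta_i\frac{\|q_{i-1}'\|_\Delta}{R_{i-1}},\tag{3.3}$$
and *steep* otherwise. Let $p_i$ be the probability that $\Delta_i$ is flat.

**Lemma 3.4.** *As $n\to\infty$,*
$$\sum_{i\ \mathrm{weak},\ 0\le i\le N-m}p_i\ \ge\ \frac{T}{8d\ell}\,n-O(1).$$

*Proof.* For a weak $i$, let $M_i$ be the larger of the two sides of (3.3) for $\Delta=\Delta_i$. We estimate the growth of $M_i$ over one period.

Let $i'<i$ be consecutive weak indices, and put $v_k=\|q_k'\|_{\Delta_i}/R_k$. The $q_k'$ satisfy the linear recurrence
$$F_{k+1}=P_k'(q_k)F_k-a_kF_{k-1}.\tag{3.4}$$
Since $|q_k|\le AR_k$ on $\Delta_i$ for $k\le i$, this gives
$$\alpha_kv_{k+1}\lesssim\max\{v_k,\;\beta_kv_{k-1}\}\qquad(0\le k\le i).\tag{3.5}$$
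The same bound holds for any polynomial solution of (3.4). As $\Delta_i\subset\Delta_{i'}$, both $v_{i'}$ and $\beta_{i'}v_{i'-1}$ are at most $M_{i'}$. Therefore
$$v_k\lesssim\frac{M_{i'}}{\alpha_{i'}\cdots\alpha_{k-1}}\qquad(i'\le k\le i).\tag{3.6}$$
With $\Pi=\alpha_{i'}\cdots\alpha_{i-1}$, we obtain
$$M_i\lesssim M_{i'}/\Pi\ \ \text{always},\qquad M_i\lesssim e^\theta\beta_iM_{i'}/\Pi\ \ \text{if $\Delta_i$ is steep}.\tag{3.7}$$

We improve the second bound once in each period. Choose $i',i$ so that $[i',i)$ contains an index $j$ with $\alpha_j\le e^{-T}$, and let $j$ be the last such index. By the choice of $T$,
$$\pi:=\alpha_{j+1}\cdots\alpha_{i-1}\ge e^{-\theta/100}.$$
Let $F_k$ and $H_k$ be the solutions of (3.4) with $(F_j,F_{j+1})=(0,1)$ and $(H_j,H_{j+1})=(1,0)$. Then $q_i'=F_iq_{j+1}'+H_iq_j'$. Put
$$\widehat F=\|F_i\|_{\Delta_i}R_{j+1}/R_i,\qquad \widehat H=\|H_i\|_{\Delta_i}R_j/R_i .$$
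We have $\widehat F,\widehat H\lesssim1/\pi$ by (3.5), and $\widehat Fv_{j+1}\le\max\{v_i,\widehat Hv_j\}$.

The polynomial $F_i$ has degree $e_i-e_{j+1}$ and leading coefficient $e_i/e_{j+1}$. Also $R_i\le R_{j+1}^{e_i/e_{j+1}}$. Hence (3.1) gives $\mathbb E\log\widehat F\ge-\kappa$. Since $\log\widehat F\le\theta/50$, Markov's inequality shows that
$$\widehat F\ge e^{-\theta}\quad\text{with probability at least }9/10.\tag{3.8}$$

Suppose that $\widehat F\ge e^{-\theta}$ and that $\Delta_i$ is steep. Then
$$v_{i-1}\lesssim\pi^{-1}\max\{v_{j+1},v_j\}\lesssim e^\theta\pi^{-2}\max\{v_i,v_j\}.$$
Steepness gives $v_i<e^{\theta-T}v_{i-1}$, so the last maximum must be $v_j$. Using (3.6) for $k=j$, we get
$$M_i\lesssim e^{\theta-T}\pi^{-2}\cdot e^\theta\beta_iM_{i'}/\Pi.\tag{3.9}$$

Now multiply these bounds over one period, starting from a weak index $k$, and put $X=\log(M_{k+m}/M_k)$. The factors $\Pi$ multiply to $\prod\alpha_i$. By (2.2) and the choice of $T$, the product of the $\beta_i$ over the weak indices is at most $e^{\theta/100}|\operatorname{Jac}f|\prod\alpha_i$. Thus (3.2), (3.7) and (3.9) give three bounds:

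- $X\le d\ell$ always;
- $X\le T/5$ if $\Delta_i$ is steep for every weak $i\in(k,k+m]$;
- $X\le-T/2$ if, in addition, the event in (3.8) occurs.

Let $p$ be the probability that $\Delta_i$ is flat for some weak $i\in(k,k+m]$. Then
$$\mathbb EX\le pd\ell+\frac T{50}-\Big(\frac9{10}-p\Big)\frac T2\le2d\ell\sum_{i}p_i-\frac T3,$$
where the sum is over those $i$. On the other hand, (3.1) for $g=q_i'$ gives
$$\mathbb E\log M_i\ge\log|e_i|-\ell\ge-n\kappa-\ell\qquad(i\le N).$$
We sum over consecutive periods and use $T/3-\kappa\ge T/4$ to get the lemma. ∎

**Lemma 3.5.** *Let $i$ be weak with $0\le i\le N-m$. Then $q_N'$ has at least $(p_i-C\kappa/\theta)e_i$ zeros $z$ in $\mathcal D_i\setminus\mathcal D_{i+m}$. Each satisfies*
$$\frac1{e_N}\log|q_N(z)|\ge\frac{\ell}{d^2e_i}.$$

*Proof.* Write $R=R_i$ and $Q=Q_i$. Take $\gamma$ as in Proposition 2.3, and put $V=|Q(\gamma)|\gtrsim R^d$. The roots of $Q$ have absolute value at most $R$, and $|\gamma|\le AR$.

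Let $r$ be the distance from $\gamma$ to the nearest root of $Q$. Then $R\lesssim r\le AR$. Let $U$ and $\overline U$ be the open and closed discs with centre $\gamma$ and radius $r$. We have $|Q|=V$ on $U$, and
$$\|Q\|_{\overline U}=V,\qquad \|Q'\|_{\overline U}\ge|d|r^{d-1}\gtrsim R^{d-1}.$$
By (2.3) and Proposition 2.3(1), we have $|q_{i+m}-Q(q_i)|\lesssim\beta_iR^d$ on $\mathcal D_i$, and this bound is less than $V$. So $q_i(z)\in U$ implies $|q_{i+m}(z)|=V>AR$. By Lemmas 2.1 and 3.3, such a point $z$ has the stated properties. It remains to count the zeros of $q_N'$ in $q_i^{-1}(U)$.

Let $\Delta'$ run over the components of $q_i^{-1}(\overline U)$, and let $\Delta\supset\Delta'$ be the corresponding component of $\mathcal D_i$. Two applications of Lemma 3.2 with $w=\gamma$ give
$$\sum_{\Delta'}\delta(\Delta')\log\frac{\|q_i'\|_\Delta}{\|q_i'\|_{\Delta'}}\le e_i\log\frac{AR}r\le C\kappa\,e_i .$$
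All terms are non-negative. Hence the components $\Delta'$ for which $\Delta$ is flat and $\|q_i'\|_{\Delta'}\ge e^{-\theta/2}\|q_i'\|_\Delta$ have total degree at least $(p_i-C\kappa/\theta)e_i$.

Fix such a $\Delta'$, and now put $v_k=\|q_k'\|_{\Delta'}/R_k$. Then $\beta_iv_{i-1}\le e^{-\theta/2}v_i$. Write $g\sim g_1$ if $\|g-g_1\|_{\Delta'}<\|g_1\|_{\Delta'}$. Differentiating (2.3), we get
$$\|q_{i+m}'-Q'(q_i)q_i'\|_{\Delta'}\lesssim e^{-\theta/2}R^dv_i,\qquad \|q_{i+m-1}'\|_{\Delta'}\lesssim R^{d/d_{i-1}}v_i.$$
Since $\|Q'(q_i)q_i'\|_{\Delta'}\gtrsim R^dv_i$, it follows that $q_{i+m}'\sim Q'(q_i)q_i'$. As $d/d_{i-1}\le d-1$, we also get $v_{i+m}\gtrsim R_{i-1}v_{i+m-1}$, and hence $v_{i+m}\ge v_{i+m-1}$.

For $k\ge i+m$ we have $\|q_k\|_{\Delta'}>AR_k$. Therefore
$$\|P_k'(q_k)\|_{\Delta'}=|d_k|\,\|q_k\|_{\Delta'}^{d_k-1}>R_k^{d_k-1}.$$
If $v_k\ge v_{k-1}$, then (3.4) gives $q_{k+1}'\sim P_k'(q_k)q_k'$ and $v_{k+1}\ge v_k$. By induction, $q_N'\sim Q'(q_i)\,W$ for a polynomial $W$.

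By Rouché's theorem, these two polynomials have equally many zeros in each maximal open subdisc of $\Delta'$. The set $\Delta'\cap q_i^{-1}(U)$ is a union of such subdiscs, and it contains $\delta(\Delta')$ solutions of $q_i=\gamma$. So it contains at least $\delta(\Delta')$ zeros of $q_N'$. ∎

*Proof of Theorem 3.1.* A point lies in $\mathcal D_i\setminus\mathcal D_{i+m}$ for at most $m$ indices $i$. By Lemmas 3.4 and 3.5, if $c_1$ is small enough,
$$\liminf_{n\to\infty}\frac{\Gamma_{nm}}n\ge\frac\ell{md^2}\Big(\frac T{8d\ell}-\frac{C\kappa}\theta\Big)\ge\frac T{16md^3}.$$
Since $T\ge c\,\ell$, Proposition 1.2 completes the proof. ∎

**Remark 3.6.** The error term in Theorem A is necessary. Over $\mathbb C_p$, let $f=(x^p+b-y,x)$ with $1<|b|\le|p|^{-1}$. Then $\|f\|>1$. But $\|Df\|=1$ on $K_f$, so $\chi(f)=0$.

## 4. Good reduction and entropy

We keep $\Omega$ non-archimedean. Following [Ka], we say that $f$ has *good reduction* if $f$ and $f^{-1}$ have integral coefficients, their degrees are preserved by reduction, and the two reductions have disjoint indeterminacy loci. The second Lyapunov exponent of $f$ is $\log|\operatorname{Jac}f|-\chi(f)$.

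**Corollary 4.1.** *Suppose that $|d!|=1$. A normal form $f$ has good reduction if and only if both of its Lyapunov exponents vanish.*

*Proof.* If both vanish, then $\|f\|=1$ by Theorem A, and $|\operatorname{Jac}f|=1$. So all $a_n$ are units, and the reduction of $f$ is a normal form of degree $d$.

Conversely, good reduction gives $G=\log^+\|\cdot\|$ by [Ka, §4]. Then $\mu_f$ is the Dirac mass at the Gauss point, where $Df$ and its inverse are integral. ∎

**Theorem 4.2.** *Suppose that $\Omega$ has residue characteristic $0$ and that $|\operatorname{Jac}f|\le1$. If $\|f\|=1$, then $h_{\rm top}(f|_{K_f})=0$. Otherwise $\mu_f$ is carried by $\Omega^2$, and $h_{\mu_f}(f)=h_{\rm top}(f|_{K_f})=\log d$.*

We use two results of Favre, Truong and Xie [FTX, Theorems 1 and 4]. The entropy of a dominant rational map is at most the logarithm of its largest dynamical degree, and an analytic self-map of an affinoid has entropy zero. The first gives $h_{\rm top}(f|_{K_f})\le\log d$. The second settles the case $\|f\|=1$, since $f$ then maps the unit bidisc, which contains $K_f$, into itself.

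For the rest of the section we assume $\|f\|>1$, so $\ell>0$. By (2.2), after a cyclic permutation we have $\beta_0<1$. We use the random discs of §3, with $A=1$ and $N=Mm$; the thresholds $T$ and $\theta$ play no role here. Write
$$R=R_0,\quad Q=Q_0,\quad X_n=q_{nm},\quad Y_n=q_{nm-1},\quad \Delta^n=\Delta_{nm}.$$
Let $\delta_n$ and $r_n$ be the degree and the radius of $\Delta^n$.

Let $\Delta^*$ be the component of $\{|q_N|\le1\}$ containing the chosen zero. Let $\zeta_n$ be the point $g\mapsto\|g(X_n,Y_n)\|_{\Delta^*}$ of the Berkovich plane over $\Omega$. Since pull-back of measures is compatible with extension of the base field, $\zeta_0$ has law $\mu_{-1,N}$. So $\zeta_n=f^n(\zeta_0)$ has law $\mu_{-1-nm,N-nm}$, which tends to $\mu_f$ as $n$ and $M-n$ tend to infinity.

**Lemma 4.3.** *One has $\mathbb E\log\delta_n\le C$. For $\mu_f$-almost every $\zeta$, the limit of $\frac1k\log\|Df^k(\zeta)\|$ exists and is positive.*

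*Proof.* Rescale $\Delta^n$ to the unit disc, and divide $X_n$ and $X_{n+1}$ by $b$ and $b^d$, where $|b|=R$. The reduction of $X_{n+1}$ is then $\widetilde Q\circ\widetilde X_n$, with $\deg\widetilde X_n=\delta_n$. By Proposition 2.3, $\widetilde Q$ has a non-zero critical value. In characteristic $0$, the composite therefore has more than $\delta_n$ distinct roots.

So $\Delta^n$ contains more than $\delta_n$ components of $\mathcal D_{(n+1)m}$, of total degree $d\delta_n$. At least $\delta_n/2$ of them have degree at most $2d$. Hence
$$\mathbb P(\delta_{n+1}\le2d\mid\Delta^n)\ge\frac1{2d}.\tag{4.1}$$
Since $\delta_0=1$ and $\delta_{n+1}\le d\delta_n$, the first assertion follows.

On $\Delta^{n+1}$ we have $|Q(X_n)|\le\max\{R,\beta_0R^d\}=(\lambda R)^d$ for a fixed $\lambda<1$. So the disc $X_n(\Delta^{n+1})$ has radius at most $\lambda R$. Its radius is also at least $R(r_{n+1}/r_n)^{\delta_n}$. Thus $r_{n+1}\le\lambda^{1/(2d)}r_n$ whenever $\delta_n\le2d$. By (4.1), there is an $\eta>0$ such that $r_{n+k}\le e^{-2\eta k}r_n$ with probability tending to $1$ as $k\to\infty$, uniformly in $n$ and $M\ge n+k$.

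In residue characteristic $0$ we have $\|X_j'\|_{\Delta^j}=R/r_j$. Lemmas 3.2 and 3.3 give
$$\mathbb E\log\big(\|X_j'\|_{\Delta^j}/\|X_j'\|_{\Delta^*}\big)\le\log R,$$
and the random variable here is non-negative. Moreover, $X_n'$ and $Y_n'$ have norm at most $e^\ell/r_n$ on $\Delta^*$.

Since $Df^k$ sends $(X_n',Y_n')$ to $(X_{n+k}',Y_{n+k}')$, Markov's inequality shows that $\|Df^k(\zeta_n)\|\ge e^{\eta k}$ with probability tending uniformly to $1$. This condition is closed, so the same holds for $\mu_f$. Kingman's subadditive ergodic theorem finishes the proof. ∎

The next lemma is a form of the known relation between radii and norms of differentials in residue characteristic $0$ (cf. Temkin [Te]).

**Lemma 4.4.** *Let $F=\Omega(x,y)$ be a valued extension generated by two elements, and suppose that $s=\inf_{b\in\Omega}|x-b|>0$. Then there is an $\Omega$-derivation $\partial$ from $F$ to a valued extension of $F$ such that $|\partial x|\ge s/2$ and $|\partial g|\le|g|$ for all $g\in F$.*

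*Proof.* Embed $F$ in an algebraically closed, spherically complete field $F'$. On $\Omega(x)$, put $\partial=\sigma\,d/dx$, where $\sigma\in\Omega$ and $s/2\le|\sigma|\le s$. The inequality $|\partial g|\le|g|$ holds for linear factors. So it holds on $\Omega(x)$ and on its completion.

Finite extensions of this completion are tame. They are obtained by successively adjoining an element $u$ whose powers form an orthogonal basis, where $u$ is either a radical or a root of a monic integral polynomial with separable irreducible reduction. In both cases $|\partial u|\le|u|$. So the inequality holds on the algebraic closure $E$ of $\Omega(x)$ in $F'$.

If $y\notin E$, the closed discs with centre $\partial b$ and radius $|y-b|$, for $b\in E$, meet pairwise. Choose $\partial y$ in their intersection. The inequality then holds for each $y-b$, and hence on $E(y)$. ∎

*Proof of Theorem 4.2.* We first show that $\mu_f$ is carried by classical points. Take $\zeta\in K_f$ such that $b_n=\|Df^n(\zeta)\|=e^{\eta n+o(n)}$ with $\eta>0$. Let $v$ be a vector over a valued extension of the residue field of $\zeta$, with $\|Df^n(\zeta)v\|\le e^\ell$ for all $n\ge0$.

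Let $\phi_n$ be a row of $Df^n(\zeta)$ of norm $b_n$. Since $|\operatorname{Jac}f|\le1$, its determinant with any row of $Df^n(\zeta)$ or $Df^{n+1}(\zeta)$ is $O(1)$. Any two rows satisfy
$$\|\phi'\|\,|\phi v|\le\max\{\|\phi\|\,|\phi'v|,\ |\det(\phi,\phi')|\,\|v\|\}.$$
Hence $\tau_n=|\phi_nv|/b_n$ satisfies $\tau_n\le\max\{\tau_{n+1},O((b_nb_{n+1})^{-1})\}$, and it tends to $0$. It follows that $\tau_n\le e^{-2\eta n+o(n)}$. The same inequality, applied to the two rows of $Df^n(\zeta)$, gives
$$\|Df^n(\zeta)v\|\le\max\{b_n\tau_n,O(1/b_n)\}\le e^{-\eta n+o(n)},$$
uniformly in $v$.

This applies to $v=(\partial x_0,\partial x_{-1})$ for every derivation with $|\partial g|\le|g|$. Put $s(\zeta)=\inf_{b\in\Omega}|x-b|(\zeta)$. Lemma 4.4, applied to the coordinates of $f^n(\zeta)$, shows that $s(f^n\zeta)\to0$. By Lemma 4.3 and Poincaré recurrence, $s=0$ almost everywhere. The same holds for the second coordinate, so $\mu_f$ is carried by $\Omega^2$.

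It remains to prove $h_{\mu_f}(f)\ge\log d$, since metric entropy is at most topological entropy. Fix $k\ge1$ and $\epsilon>0$. Choose $r<1$ so small that $x_{km}$ varies by at most $R$ on every bidisc of radius $r$ inside the bidisc of radius $e^\ell$ over $L$.

By inner regularity, finitely many disjoint open bidiscs $B_1,\dots,B_s$ of radius $r$, with centres in $\Omega^2$, have total measure greater than $1-\epsilon$. Together with their complement $B_0$, they form a partition $\mathcal P$. Its boundaries contain no classical point, so they are $\mu_f$-null.

Fix $\Delta^n$ with $n\ge1$. For $j\ge1$, the set of $t\in\Delta^n$ with $(X_n(t),Y_n(t))\in B_j$ is a union of at most $\delta_n+d\delta_{n-1}$ discs. Indeed, $X_n$ has degree $\delta_n$ on $\Delta^n$, and $Y_n$ has degree at most $d\delta_{n-1}$ on $\Delta^{n-1}$. If $\zeta_n\in B_j$, one of these discs contains $\Delta^*$. By the choice of $r$, that disc lies in $\Delta^{n+k}$, and so determines it.

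If $\zeta_n\in B_0$, there are at most $d^k\delta_n$ possibilities for $\Delta^{n+k}$. By Lemma 4.3, the conditional Shannon entropy therefore satisfies
$$H\big(\Delta^{n+k}\mid\Delta^n,\mathcal P(\zeta_n)\big)\le C+k\log d\cdot\mathbb P(\zeta_n\in B_0).$$
Also $H(\Delta^M)=\mathbb E\log(d^M/\delta_M)\ge M\log d-C$. Summing over the multiples $n$ of $k$, we get
$$H\big(\mathcal P(\zeta_0),\dots,\mathcal P(\zeta_{M-1})\big)\ge M\big((1-\epsilon)\log d-C/k\big)-o(M).$$
Cut this itinerary into blocks of a fixed length, as in Misiurewicz's proof of the variational principle, and apply Lemma 1.1. We obtain $h_{\mu_f}(f,\mathcal P)\ge(1-\epsilon)\log d-C/k$. Since $k$ and $\epsilon$ are arbitrary, the proof is complete. ∎

## 5. Lyapunov exponents over $\mathbb C$

To sum over all places, we need the archimedean counterpart of Theorem 3.1. Cantat and Dujardin [CD, Theorem E] prove such a bound when the $a_n$ are fixed, and they also allow the $a_n$ to vary at a controlled rate. We need constants independent of the $a_n$, so we include a proof.

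We use the following consequence of the Riemann–Hurwitz formula. For a complex polynomial $q$, the number of components of $\{|q|<r\}$ is one more than the number of critical points outside this set.

**Proposition 5.1.** *If $\Omega=\mathbb C$, then $\chi(f)\ge c\,\ell-C$.*

*Proof.* By Proposition 1.2 and (1.2), we may assume that $\ell$ is large and $\log|\operatorname{Jac}f|\le\ell/2$. By (2.2), some residue class of indices $i$ modulo $m$ satisfies $\beta_i\le e^{-\ell/(2m)}$. For $i$ in this class, let $R=R_i$, $Q=Q_i$ and $V=|Q(\gamma)|$ be as in Proposition 2.3. Then $cR^d\le V\le CR^d$.

Fix $y$ with $|y|=1$, and put $z_k=|q_k(t)|/R_k$. If $z_k\ge\max\{4,z_{k-1}\}$, then (1.1) gives
$$\big|q_{k+1}(t)/q_k(t)^{d_k}-1\big|\le1/3\tag{5.1}$$
and $z_{k+1}>z_k$. Since $z_{-1}\le1$, we always have $z_{k-1}\le\max\{4,z_k\}$, and (5.1) holds from the first index with $z_k\ge4$ onwards.

Let $N=nm$ and $g=e_N^{-1}\log^+|q_N|$. By (5.1), for $k\le N$,
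$$g(t)\ge\frac{\log|q_k(t)|-1/2}{e_k}\qquad\text{if }z_k\ge4.\tag{5.2}$$

Take $i\in[0,N-m]$ in the chosen class. The $e_i$ solutions of $q_i=\gamma$ are critical points of $Q\circ q_i$. So $\{|Q\circ q_i|<V/2\}$ has at least $e_i+1$ components. Let $W$ be one of them. On $\overline W$ we have $z_i,z_{i-1}\le C$, and (2.3) gives
$$|q_{i+m}-Q\circ q_i|\le C\beta_iR^d<V/4 .$$
Hence $|q_{i+m}|\ge V/4\ge4R$ on $\partial W$. By Rouché's theorem, $q_{i+m}$ has a zero in $W$. By (5.1) and Rouché's theorem again, so does $q_N$. By (5.2), on $\partial W$ we have
$$g>s_i:=\frac{\log V-2}{e_{i+m}}>0 .$$

It follows that $\{g<s_i\}$ has at least $e_i+1$ components. So $q_N$ has at least $e_i$ critical points with $g\ge s_i$. Since $s_{i+m}=s_i/d$, we get
$$\Gamma_N\ge\sum_ie_i(s_i-s_{i+m})\ge(n-1)\,\frac{d-1}{d^2}\,(\log V-2).$$
Finally $\log V\ge\ell-C$ by Lemma 2.1, and Proposition 1.2 applies. ∎

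## 6. Global theory of Lyapunov exponents

Let $K$ be a number field, or the function field of a smooth projective curve over an algebraically closed field in which $d!\ne0$. In the second case we use the absolute values $e^{-\operatorname{ord}_v}$ and put $n_v=1$.

For a normal form $f$ over $K$, let $\chi_v(f)$ be its Lyapunov exponent over the completed algebraic closure of $K_v$. For almost all $v$ we have $\|f\|_v=|d!|_v=1$, and then $\chi_v(f)=0$ by Theorem A. So $h_{\rm Lyap}(f)=\sum_vn_v\chi_v(f)$ is a finite sum.

Over number fields, neither $h$ nor $h_{\rm Lyap}$ depends on the field of definition. Cyclic permutation of the factors and diagonal conjugation by roots of unity preserve every $\|f\|_v$ and every $\chi_v(f)$. Both heights are therefore functions of the conjugacy class over $\overline{\mathbb Q}$.

**Theorem 6.1.** *Let $f$ be a normal form of degree $d$ over $K$.*

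1. *One has $h_{\rm Lyap}(f)\ge0$, with equality if and only if $\chi_v(f)=\log|d|_v$ for all $v$.*
2. *If $K$ is a number field, then*
$$c\,h(f)-C\le h_{\rm Lyap}(f)\le(d-1)h(f)+C,$$
*where $c$ and $C$ depend only on $d$.*
3. *If $K$ is a function field, then $c\,h(f)\le h_{\rm Lyap}(f)\le(d-1)h(f)$. In particular, $h_{\rm Lyap}(f)=0$ if and only if all $a_n$ and $c_{n,l}$ are constant.*

*Proof.* Part (1) follows from Proposition 1.2 and the product formula.

Let $\kappa_v$ be the constant of §1 at $v$. By Lemmas 2.1 and 2.2, Theorem 3.1 and Proposition 5.1, every place satisfies
$$c\log\|f\|_v-C\kappa_v\le\chi_v(f)\le(d-1)\log\|f\|_v+C\kappa_v,$$
with $c$ and $C$ independent of $v$. Over a number field, $\sum_vn_v\kappa_v=1+\log d!$. Over a function field, every $\kappa_v$ is zero. Summing over $v$ gives (2) and (3). ∎

**Corollary 6.2.** *For every $B$, the normal forms of degree $d$ over $\overline{\mathbb Q}$ with $h_{\rm Lyap}(f)\le B$ have bounded height. Only finitely many of them are defined over number fields of bounded degree. This applies in particular to those with $\chi_v(f)=\log|d|_v$ for all $v$.*

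*Proof.* Theorem 6.1 bounds $h(f)$, which is the Weil height of the point $(a_n,c_{n,l})$. There are finitely many sequences $(d_0,\dots,d_{m-1})$ with product $d$, so Northcott's theorem applies. ∎
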